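# Killing traces, nonlinear eigenvalues and analytic hypoellipticity on Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Rothschild's conjecture that a sub-Laplacian on a Carnot group is analytic hypoelliptic only if the group is abelian or Métivier. We also prove the Helffer–Robert–Wang conjecture that $-\Delta+(P(x)-\lambda)^2$, with $P$ a positive elliptic polynomial, has eigenvalues in every dimension. For this pencil we obtain the asymptotic directions of the eigenvalues, a Weyl law, and completeness of the root vectors. Both conjectures follow from an elliptic trace formula resembling the Strohmaier–Zelditch trace formula for a Killing flow.

## 1. Results

### Carnot groups

Let $G$ be a Carnot group with stratified Lie algebra $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_r$. A sub-Laplacian is an operator $\mathcal L=-\sum X_j^2$, where $(X_j)$ is a basis of $\mathfrak g_1$. It is *analytic hypoelliptic* if $u$ is real analytic on every open set where $\mathcal Lu$ is. The group is *Métivier* if $r=2$ and $[X,\mathfrak g_1]=\mathfrak g_2$ for all nonzero $X\in\mathfrak g_1$.

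In step two, $\mathcal L$ is analytic hypoelliptic if $G$ is Métivier (Métivier [M]), and only then (Helffer [H]). Analytic hypoellipticity also fails on groups with an Engel quotient, by [H] and a one-dimensional eigenvalue theorem of Pham The Lai and Robert [PR]. Christ [C1, C2] developed this approach further by ordinary differential equation methods. Rothschild [Ro] conjectured that it fails on every nonabelian group that is not Métivier. The conjecture is stated in this form, as an open problem, in [GR].

**Theorem 1.** *A sub-Laplacian on a Carnot group $G$ is analytic hypoelliptic if and only if $G$ is abelian or Métivier. If $r\ge3$ and the step-two quotient of $G$ is Métivier, then $\mathcal Lu=0$ has a solution near the identity that lies in no Gevrey class of order $s<3$.*

The new case is that of a Métivier step-two quotient with $r\geq 3$ and $\dim\mathfrak g_1>2$. Such groups have no Engel quotient. An example is the complex Engel group, viewed as a real group.

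### Nonlinear eigenvalues

Let $P$ be a real polynomial on $\mathbb R^d$ of degree $m\ge2$ whose leading homogeneous part $p$ is positive away from $0$. Put
$$H(\lambda)=-\Delta+(P-\lambda)^2,\qquad L=H(0),\qquad \rho=\frac{d(m+1)}m,\qquad \phi_0=\frac{m\pi}{2(m+1)}.$$
The eigenvalues $\lambda_j$ of the pencil are those of
$$\mathcal A(u,v)=(v,\,-Lu+2Pv)\quad\text{on }\operatorname{Dom}(L^{1/2})\oplus L^2 .$$
We list them by increasing modulus, with algebraic multiplicity.

Existence of eigenvalues was known in these cases:

- $d=1$ [PR, C1];
- $d=2,3$ with $P$ homogeneous and $m$ large (Chanillo–Helffer–Laptev [CHL]);
- all even $d$ (Helffer–Robert–Wang [HRW]);
- $d=3$, and some classes of polynomials for $d=5,7$ (Aboud–Robert [AR]).

Existence in every dimension is conjectured in [CHL, HRW]; see also [R, AR]. For even $d$, Robert [R] bounded the counting function above and below by multiples of $r^\rho$. Eigenvalue asymptotics [Y] and completeness [PR] were known only for $d=1$. Location and completeness in higher dimensions are listed as open in [R].

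**Theorem 2.** *For every $d\ge1$ there are infinitely many eigenvalues, and:*

*(a) $|\arg\lambda_j|\to\phi_0$.*

*(b) As $r\to\infty$,*
$$\#\{j:|\lambda_j|\le r\}\sim\frac{2}{(2\pi)^d}\operatorname{Vol}\{(x,\xi):|\xi|+p(x)\le1\}\,r^{\rho}.$$

*(c) The root vectors of $\mathcal A$ span a dense subspace. In particular, the generalized eigenfunctions of the pencil are complete in $L^2(\mathbb R^d)$.*

### Method

Strohmaier and Zelditch [SZ] treat a quadratic pencil that does not factor by regarding its eigenvalues as the spectrum of a Killing field on the solutions of a stationary wave equation. They compute the trace of the Killing flow from a Green's function on the translated diagonal, integrated over a slice. The singularity at zero translation gives their Weyl law.

Our pencil has a similar interpretation through the stationary elliptic equation $(-\Delta_x+(D_y-P)^2)u=0$. Here $\mathcal A$ is the Killing field $D_y$ acting on Cauchy data. We show that the trace $\sum_{\operatorname{Im}\lambda_j>0}e^{iy\lambda_j}$ is singular at $y=0$. We use regularized determinants and the Feynman–Kac formula, which allows the magnetic fields and several Killing fields that Theorem 1 needs.

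The power traces used in [HRW, AR] combine the contributions of the two rays $\arg\lambda=\pm\phi_0$. Their leading term carries the factor $\cos(\rho\phi_0)=\cos(d\pi/2)$, which vanishes for odd $d$. The Killing trace sees only one ray.

## 2. A trace formula

Write $D=-i\nabla$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Let $A:\mathbb R^d\to\mathbb R^d$ and $P=(P_1,\dots,P_k):\mathbb R^d\to\mathbb R^k$ be polynomial maps, and put $n=d+k$. Assume:

**(H)** $\deg P\le m$, where $m\ge2$, and the degree-$m$ part of $P_1$ has no critical point other than $0$.

For $\lambda\in\mathbb C^k$ define
$$H(\lambda)=(D-A)^2+\sum_{a=1}^k(P_a-\lambda_a)^2$$
as a form on $\mathcal V=\{u\in L^2:(D-A)u,\ Pu\in L^2\}$, in which $C_c^\infty$ is dense. Call $\lambda$ an eigenvalue if $H(\lambda):\mathcal V\to\mathcal V^*$ is not injective.

Let $b$ be the standard Brownian bridge in $\mathbb R^d$ on $[0,1]$, and put $\omega=x+\sqrt{2t}\,b$. A bar over a function of the loop denotes its average over $[0,1]$. For continuous $U\ge0$, the Feynman–Kac–Itô formula [S1, BHL] gives
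$$\operatorname{Tr}e^{-t((D-A)^2+U)}=(4\pi t)^{-d/2}\,\mathbb E\int\exp\Big(-i\oint_\omega A-t\,\overline{U(\omega)}\Big)dx \tag{1}$$
whenever either side is finite for $A=0$. The line integral is a Stratonovich integral. By Jensen's inequality, (1) is at most $(4\pi t)^{-d/2}\int e^{-tU}dx$.

**Lemma 3.** *For real $\lambda$ and $t>0$,*
$$H(\lambda)\ge c\big(\langle x\rangle+\langle\lambda\rangle^{1/m}\big),\qquad \operatorname{Tr}e^{-tH(\lambda)}\le Ct^{-3d/2}e^{-ct\langle\lambda\rangle^{1/m}}.$$

*Proof.* Let $u\in C_c^\infty$ and $q=\langle H(\lambda)u,u\rangle$. By (H), the field $\nu=\nabla P_1/\langle\nabla P_1\rangle$ has bounded divergence, and $\nu\cdot\nabla P_1\ge c|x|-C$. Integrate $\operatorname{div}((P_1-\lambda_1)|u|^2\nu)$ and use $|\nabla|u||\le|(D-A)u|$. This gives
$$\int|x||u|^2\le C(q+\|u\|^2).$$
Rescaling the inequality $-\Delta+|x|\ge c$ and applying it to $|u|$ gives $\|u\|^2\le\varepsilon\int|x||u|^2+C_\varepsilon q$ for every $\varepsilon>0$. Hence $\int\langle x\rangle|u|^2\le Cq$. Since $\langle\lambda\rangle^{1/m}\le C(\langle x\rangle+|P-\lambda|^2)$, the first claim follows.

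Consequently $H(\lambda)\ge\frac12(D-A)^2+c(\langle x\rangle+\langle\lambda\rangle^{1/m})$. The min–max principle and the bound after (1) give the second claim. ∎

For real $y$ set
$$\Theta(t,y)=(2\pi)^{-k}\int_{\mathbb R^k}e^{iy\lambda_1}\operatorname{Tr}e^{-tH(\lambda)}\,d\lambda .$$
This is the heat kernel of the associated stationary operator on $\mathbb R^{d}\times\mathbb R^k$, evaluated on the diagonal translated by $y$ and integrated over the slice $\mathbb R^d$.

Write $\overline{|P(\omega)-\lambda|^2}=|\overline{P(\omega)}-\lambda|^2+\operatorname{Var}P(\omega)$. The $\lambda$-integral of (1) is then Gaussian, and
$$\Theta(t,y)=(4\pi t)^{-n/2}e^{-y^2/4t}J(t,y),$$
$$J(t,y)=\mathbb E\int\exp\Big(iy\,\overline{P_1(\omega)}-i\oint_\omega A-t\operatorname{Var}P(\omega)\Big)dx. \tag{2}$$
Fubini's theorem applies because Lemma 3 with $A=0$ gives
$$(4\pi t)^{-n/2}\,\mathbb E\int e^{-t\operatorname{Var}P(\omega)}dx\le Ct^{-3d/2-km}e^{-ct}. \tag{3}$$
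Thus, for $y>0$, the following integral converges absolutely:
$$W(y)=\int_0^\infty\Theta(t,y)\,\frac{dt}t .$$

We use the regularized determinant on the Schatten class $\mathfrak S_N$ [S2, Ch. 9]. The function $\det_N(1+K)$ is holomorphic in $K$ and bounded by $\exp(C\|K\|_N^N)$. It vanishes exactly when $1+K$ is not invertible, and it is positive when $1+K>0$. Its logarithmic derivative is
$$\partial\log{\det}_N(1+K)=\operatorname{Tr}\Big[\Big((1+K)^{-1}-\sum_{j=0}^{N-2}(-K)^j\Big)\partial K\Big]. \tag{4}$$

Fix an integer $N>3d+km$, and put $M=2N+2$ and $L=H(0)$. Lemma 3 gives $L^{-1/2}\in\mathfrak S_N$, and each $P_aL^{-1/2}$ is bounded. So
$$K(\lambda)=L^{-1/2}H(\lambda)L^{-1/2}-1$$
is a quadratic polynomial with values in $\mathfrak S_N$. The function $\mathcal D(\lambda)=\det_N(1+K(\lambda))$ is entire of order at most $2N$ and positive on $\mathbb R^k$. Its zeros are the eigenvalues.

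**Proposition 4.** *The function $\partial_{\lambda_1}^M\log\mathcal D$ is integrable on $\mathbb R^k$, and for $y>0$,*
$$(2\pi)^{-k}\int_{\mathbb R^k}e^{iy\lambda_1}\,\partial_{\lambda_1}^M\log\mathcal D(\lambda)\,d\lambda=-(iy)^MW(y).$$

*Proof.* For real $\lambda$ and $\mu\ge0$ put
$$K=K(\lambda)+\mu L^{-1},\qquad F=\log{\det}_N(1+K),\qquad R=(H(\lambda)+\mu)^{-1}.$$
Then $1+K=S^*S$, where $S=R^{-1/2}L^{-1/2}$ is bounded and invertible. Conjugation by $S$ takes $(1+K)^{-1}L^{-1/2}XL^{-1/2}$ to $R^{1/2}XR^{1/2}$.

The operator under the trace in (4) equals $(-K)^{N-1}(1+K)^{-1}\partial K$. It is analytic in trace norm, so we may differentiate under the trace. The polynomial terms in (4) disappear after $N-1$ further derivatives in $\mu$, or $M-1$ further derivatives in $\lambda_1$. The first computation gives
$$\partial_\mu^NF=(-1)^{N-1}(N-1)!\operatorname{Tr}R^N=(-1)^{N-1}\int_0^\infty t^{N-1}e^{-\mu t}\operatorname{Tr}e^{-tH(\lambda)}dt .$$
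The second expresses $\partial_{\lambda_1}^MF$ as a fixed linear combination of traces of products. Each product has $j$ factors $R$ and $M-2j$ factors $R^{1/2}(P_1-\lambda_1)R^{1/2}$, for some $j$. Since $\|(P_1-\lambda_1)R^{1/2}\|\le1$, Hölder's inequality gives
$$|\partial_{\lambda_1}^MF|\le C\operatorname{Tr}R^{M/2}\le C\operatorname{Tr}R^N .$$
By Lemma 3, $\operatorname{Tr}R^N$ is integrable in $\lambda$, and it decreases to $0$ as $\mu\to\infty$. Therefore
$$g(\mu)=(2\pi)^{-k}\int e^{iy\lambda_1}\partial_{\lambda_1}^MF\,d\lambda$$
is continuous on $[0,\infty)$ and tends to $0$ at infinity.

Take the Fourier transform in $\lambda$ of $\partial_\mu^N(\partial_{\lambda_1}^MF)=\partial_{\lambda_1}^M(\partial_\mu^NF)$. Both bracketed functions have an integrable majorant independent of $\mu$, and $M$ is even. So, as distributions on $\mu>0$,
$$g^{(N)}(\mu)=(iy)^M(-1)^{N-1}\int_0^\infty t^{N-1}e^{-\mu t}\Theta(t,y)\,dt .$$
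The function $-(iy)^M\int_0^\infty e^{-\mu t}\Theta(t,y)\,dt/t$ has the same $N$th derivative and also tends to $0$. Its difference from $g$ is a polynomial tending to $0$, so it vanishes. Set $\mu=0$. ∎

We will use the identity
$$\int_0^\infty(4\pi s)^{-n/2}e^{-\eta^2/4s}\,\frac{ds}s=c_n\eta^{-n},\qquad c_n=\pi^{-n/2}\Gamma(n/2),\quad|\arg\eta|<\frac\pi4. \tag{5}$$

## 3. Quadratic coefficients

**Proposition 5.** *Suppose that all components of $A$ and $P$ are quadratic forms, and that $P_1(x)=Qx\cdot x$ with $Q$ symmetric and invertible. Put $I_Q=\pi^{d/2}|\det Q|^{-1/2}e^{i\pi\operatorname{sgn}Q/4}$. Then*
$$W(y)\sim c_nI_Q\,y^{-n-d/2}\qquad(y\downarrow0),$$
*and $H$ has an eigenvalue in $\mathbb C^k$.*

*Proof.* Hypothesis (H) holds with $m=2$. In (2) put $t=sy^2$ and $x=y^{-1/2}u$. Then $\omega=y^{-1/2}(u+\varepsilon b)$ with $\varepsilon=\sqrt{2s}\,y^{3/2}$. Since $\int_0^1db=0$, we get
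$$y^{d/2}J(sy^2,y)=\mathbb E\,I,\qquad I=\int e^{iQu\cdot u+i\beta(u)-v(u)}du,$$
where
$$\beta(u)=\overline{P_1(u+\varepsilon b)-P_1(u)}-\sqrt{2s}\int_0^1\big(A(u+\varepsilon b)-A(u)\big)\circ db,$$
$$v(u)=s\operatorname{Var}\big(P(u+\varepsilon b)-P(u)\big).$$
Here $\beta$ is real and affine, and $v$ is a nonnegative polynomial of degree at most two. For fixed $s$ and almost every $b$, all their coefficients tend to $0$ with $y$. By (3), $e^{-v}$ is almost surely integrable, so the matrix $B$ of the quadratic part of $v$ is almost surely positive definite.

With $E=B-iQ$, we have
$$\int e^{-Eu\cdot u+\zeta\cdot u}du=\pi^{d/2}(\det E)^{-1/2}e^{E^{-1}\zeta\cdot\zeta/4}.$$
Because $Q$ is invertible, this shows that $I\to I_Q$ as $y\to0$.

The same formula gives a uniform bound. Translate $u$ so that $v$ is smallest at $0$. Then $\zeta$ is purely imaginary, and the constant factor in the integrand has modulus at most $1$. Also $\operatorname{Re}E^{-1}\ge0$, and simultaneous diagonalization of $B$ and $Q$ shows that $|\det E|\ge|\det Q|$. Hence $|I|\le|I_Q|$.

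Dominated convergence and (5) now give
$$y^{n+d/2}W(y)=\int_0^\infty(4\pi s)^{-n/2}e^{-1/4s}\,\mathbb EI\,\frac{ds}s\longrightarrow c_nI_Q\ne0 .$$
If $\mathcal D$ had no zeros, Hadamard's theorem would make $\log\mathcal D$ a polynomial of degree at most $2N$ in $\lambda_1$. Proposition 4 would then give $W\equiv0$, a contradiction. ∎

## 4. Proof of Theorem 1

In step one $\mathcal L$ is elliptic, and step two is covered by [M, H]. Failure of analytic hypoellipticity lifts from a quotient by pulling back functions. So we may assume that $r\ge3$ and
$$[Y,\mathfrak g_1]=\mathfrak g_2\qquad\text{for all }0\ne Y\in\mathfrak g_1. \tag{6}$$
Since $[Y,Y]=0$, this forces $\dim\mathfrak g_2<\dim\mathfrak g_1$. We reduce to a pencil, following the strategy of [H].

Choose $0\ne\ell\in\mathfrak g_3^*$ and extend it by zero on the other layers. Give $\mathfrak g_1$ the inner product for which the basis defining $\mathcal L$ is orthonormal. Put
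$$\mathfrak k=\{Y\in\mathfrak g_1:\ell([Y,\mathfrak g_2])=0\},\qquad \mathfrak e=\mathfrak k^\perp .$$
Then $k=\dim\mathfrak k\ge\dim\mathfrak g_1-\dim\mathfrak g_2\ge1$. Also $d=\dim\mathfrak e\ge1$, because $[\mathfrak g_1,\mathfrak g_2]=\mathfrak g_3$. Choose orthonormal bases $(X_j)$ of $\mathfrak e$ and $(Y_a)$ of $\mathfrak k$, so that $\mathcal L=-\sum X_j^2-\sum Y_a^2$.

The subspace $\mathfrak h=\mathfrak k\oplus\mathfrak g_2\oplus\dots\oplus\mathfrak g_r$ is an ideal. Both $\ell$ and the projection $h\mapsto h_1\in\mathfrak k$ vanish on $[\mathfrak h,\mathfrak h]$. Hence $\exp h\mapsto(h_1,\ell(h))$ is a homomorphism from $\exp\mathfrak h$ to $\mathfrak k\times\mathbb R$. The products $\exp h\exp x$, with $h\in\mathfrak h$ and $x\in\mathfrak e$, give global analytic coordinates on $G$. Define the analytic submersion
$$\Phi(\exp h\exp x)=(x,y,z)=(x,h_1,\ell(h))\in\mathbb R^d\times\mathbb R^k\times\mathbb R .$$

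Let $X\in\mathfrak g_1$ have $\mathfrak e$-component $X'$. Then $\exp x\exp(sX)=\exp\alpha(s)\exp(x+sX')$, where $\alpha(s)\in\mathfrak h$, $\alpha(0)=0$ and
$$\alpha'(0)=e^{\operatorname{ad}x}X-\frac{e^{\operatorname{ad}x}-1}{\operatorname{ad}x}X'.$$
Reading off the first and third layers shows that $\Phi$ maps $X_j$ to $\partial_{x_j}-A_j(x)\partial_z$ and $Y_a$ to $\partial_{y_a}-P_a(x)\partial_z$, with
$$A_j(x)=-\tfrac13\ell([x,[x,X_j]]),\qquad P_a(x)=-\tfrac12\ell([x,[x,Y_a]]).$$
Thus $\mathcal L(U\circ\Phi)=(\mathcal MU)\circ\Phi$, where
$$\mathcal M=\sum_j(D_{x_j}-A_jD_z)^2+\sum_a(D_{y_a}-P_aD_z)^2 .$$

We claim that $P_1$ is nondegenerate. Consider the bilinear form $\ell([x,[x',Y_1]])$ on $\mathfrak g_1$. It is symmetric, by the Jacobi identity and $\ell([[x,x'],Y_1])=0$. It vanishes when $x\in\mathfrak k$, and hence also when $x'\in\mathfrak k$. If $x\in\mathfrak e$ lies in the radical of its restriction to $\mathfrak e$, then $\ell([x,[\mathfrak g_1,Y_1]])=0$. By (6) this means $x\in\mathfrak k$, so $x=0$.

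Proposition 5 now gives $\lambda\in\mathbb C^k$ and $0\ne f\in L^2$ with $H(\lambda)f=0$. This equation has principal part $-\Delta$ and polynomial coefficients. So $f$ is real analytic, and interior estimates on unit balls show that each derivative of $f$ grows at most polynomially. As in Baouendi–Goulaouic [BG], set
$$U(x,y,z)=\int_0^\infty e^{i\tau^3z+i\tau\lambda\cdot y-\tau}f(\tau x)\,d\tau .$$
This function is smooth where $|\operatorname{Im}\lambda\cdot y|<1$. Since $A$ and $P$ are quadratic forms, applying $\mathcal M$ replaces $f$ by $\tau^2H(\lambda)f$ in the integrand. Hence $\mathcal MU=0$.

Choose a multi-index $\gamma$ with $\partial^\gamma f(0)\ne0$. Then, for every $j$,
$$|\partial_x^\gamma\partial_z^jU(0)|=|\partial^\gamma f(0)|\,(3j+|\gamma|)!\,.$$
So $U$ is in no Gevrey class of order $s<3$ near $0$. Since $\Phi$ is a linear surjection in the coordinates $(h,x)$, the same holds for the solution $U\circ\Phi$. ∎

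## 5. Rotation towards a wave equation

From now on $k=1$, $A=0$, and $P$ is as in Theorem 2. Euler's identity gives (H). Adding a constant to $P$ changes $\mathcal A$ only by a shift and a bounded similarity, so we assume $P\ge0$. We use the norm $\|u\|_{\mathcal V}^2=\|\nabla u\|^2+\|\langle x\rangle^mu\|^2$. Put
$$\theta_0=\frac{\pi}{2(m+1)},\qquad\text{so that}\qquad\phi_0=m\theta_0=\frac\pi2-\theta_0 .$$

If $P=p$, the substitution $x\mapsto e^{i\theta_0}x$, $\lambda=e^{i\phi_0}z$ turns $H(\lambda)$ into a multiple of the stationary wave pencil $-\Delta-(p-z)^2$. Its Killing energy on the forward characteristic sheet is $p+|\xi|$. The constant in Theorem 2(b) is therefore the analogue of the symplectic volume in [SZ]. We approach this angle by complex scaling [AC].

**Proposition 6.** *For each $\delta>0$ there is a constant $C$ with the following property. If $|\lambda|\ge C$ and $\big||\arg\lambda|-\phi_0\big|\ge\delta$, then $H(\lambda)$ is invertible and*
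$$\|H(\lambda)^{-1}\|_{\mathcal V^*\to\mathcal V}\le\exp(C|\lambda|^{1+1/m}).$$
*If moreover $\lambda>0$ or $|\arg\lambda|\ge3\pi/5$, this norm is $O(|\lambda|^4)$.*

*Proof.* Take $\delta$ small. By complex conjugation we may assume $\phi=\arg\lambda\in[0,\pi]$. Let $\theta_1=\theta_0-\delta/(2m)$ and $0\le\theta\le\theta_1$. A dot denotes $\partial_\theta$.

*Step 1: the deformation.* For large $|x|$ consider the equation
$$P(e^{i\theta}(1+a)x)=e^{im\theta}P(x).$$
After division by $e^{im\theta}p(x)$ it is smooth in $(a,\theta,1/|x|,x/|x|)$, and at $1/|x|=0$ it reads $(1+a)^m=1$. The implicit function theorem gives a solution $a_\theta(x)$ with $a_0=0$ and $\partial_\theta^j\partial_x^\alpha a_\theta=O(|x|^{-1-|\alpha|})$.

Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For large $r_0$ put
$$\gamma(x)=e^{i\theta}\big(1+\chi(|x|/r_0)a_\theta(x)\big)x .$$
Then $\partial_x\gamma=e^{i\theta}(1+O(1/r_0))$, and $P\circ\gamma-e^{im\theta}P$ is supported in $|x|\le2r_0$. Define complex vector fields $Z_j$ on $\mathbb R^d$ by $Z_j\gamma_l=\delta_{jl}$, and set
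$$H_\theta=-\sum_jZ_j^2+(P\circ\gamma-\lambda)^2,\qquad V=\sum_j\dot\gamma_jZ_j .$$
This is a $C^1$ family of bounded maps $\mathcal V\to\mathcal V^*$, with $H_0=H(\lambda)$. The vector fields $\dot Z_j$ and $[V,Z_j]$ both send $\gamma_l$ to $-Z_j\dot\gamma_l$, so they coincide. Also $\partial_\theta(P\circ\gamma)=V(P\circ\gamma)$. Therefore
$$\dot H_\theta=[V,H_\theta]. \tag{7}$$

*Step 2: energy estimates.* Put $z=e^{-im\theta}\lambda$ and $\kappa=(m+1)\theta\le(m+1)\theta_1<\pi/2$. Let $w$ be smooth with $|w|=1$ and bounded gradient. Integration by parts gives, for $u\in\mathcal V$,
$$\begin{aligned}\operatorname{Re}\big(e^{-i(m-1)\theta}\langle wH_\theta u,u\rangle\big)\ge{}&\int\big(\operatorname{Re}(we^{-i\kappa})-C/r_0\big)|\nabla u|^2+\int\operatorname{Re}\big(we^{i\kappa}(P-z)^2\big)|u|^2\\&-C'\|u\|\big(\|\nabla u\|+\|(P-z)u\|+\|u\|\big).\end{aligned} \tag{8}$$
Only $C'$ depends on $r_0$ and $\|\nabla w\|_\infty$. In every use of (8) below, $\operatorname{Re}(we^{-i\kappa})\ge c_\delta>0$. We fix $r_0$ so that $C/r_0<c_\delta/2$.

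Taking $w=1$ gives, for all $\theta$ and $\lambda$,
$$\operatorname{Re}\big(e^{-i(m-1)\theta}\langle H_\theta u,u\rangle\big)\ge c\|u\|_{\mathcal V}^2-C\langle\lambda\rangle^2\|u\|^2. \tag{9}$$
Let $\sigma=Ce^{i(m-1)\theta}\langle\lambda\rangle^2$. By Lax–Milgram, $R=(H_\theta+\sigma)^{-1}:\mathcal V^*\to\mathcal V$ exists and is uniformly bounded. The embedding $\mathcal V\subset L^2$ is compact, so $H_\theta$ is Fredholm of index zero. When $S_\theta=H_\theta^{-1}$ exists, the identity $S_\theta=R+\sigma R^2+\sigma^2RS_\theta R$ gives
$$\|S_\theta\|_{\mathcal V^*\to\mathcal V}\le C\langle\lambda\rangle^4(1+\|S_\theta\|). \tag{10}$$
Unmarked operator norms are on $L^2$.

If $u\in\mathcal V$ and $H_\theta u$ lies in the Schwartz space $\mathcal S$, then $u\in\mathcal S$. Indeed, apply (9) to $gu$, where $g=\min(\langle x\rangle,T)^j$. Since $|\nabla g|\le jg$, this gives $\|gu\|_{\mathcal V}\le C_{j,\lambda}(\|gH_\theta u\|+\|gu\|)$. Outside a fixed ball the last term is absorbed on the left. Letting $T\to\infty$ shows that $\langle x\rangle^ju\in L^2$ for all $j$, and interior elliptic estimates handle the derivatives.

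For $u\in\mathcal S$, apply (9) to $\langle x\rangle u$. Since $[H_\theta,\langle x\rangle]u=O(|\nabla u|+|u|)$, we get
$$\|\langle x\rangle u\|_{\mathcal V}\le C\big(\|H_\theta u\|+\langle\lambda\rangle\|\langle x\rangle u\|\big).$$
Young's inequality gives $\langle\lambda\rangle\langle x\rangle\le\varepsilon\langle x\rangle^{m+1}+C_\varepsilon\langle\lambda\rangle^{1+1/m}$. The coefficients of $V$ and $V^*$ are $O(\langle x\rangle)$. Hence
$$\|Vu\|+\|V^*u\|\le C\big(\|H_\theta u\|+\langle\lambda\rangle^{1+1/m}\|u\|\big). \tag{11}$$
The Schwartz regularity and (11) also hold for $H_\theta^*$, with the same proofs.

*Step 3: invertibility at one angle.* Suppose first that $\phi\le\phi_0-\delta$. Take $\theta=\phi/m$ and $w=1$, so that $z=|\lambda|$. By Lemma 3, the right side of (8) is at least
$$c\langle H(|\lambda|)u,u\rangle-C\|u\|^2\ge(c'|\lambda|^{1/m}-C)\|u\|^2 .$$

Suppose next that $\phi\ge\phi_0+\delta$. Take $\theta=0$ if $\phi\ge3\pi/5$, and $\theta=\theta_1$ otherwise. Then $\delta\le\arg z\le\pi$, so $|P-z|\ge c(P+|\lambda|)$. Put
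$$\psi=\arg(P-z)\in[\arg z-\pi,\,0],\qquad w=e^{-i\psi}.$$
We have $|\nabla w|\le|\nabla P|/|P-z|\le C$, and
$$-\frac\pi2+\frac\delta2\le\phi+\theta-\pi\le\kappa+\psi\le(m+1)\theta_1<\frac\pi2 .$$
The two real parts on the right of (8) are $\cos(\kappa+\psi)$ and $|P-z|^2\cos(\kappa+\psi)$. So the right side is at least $(c|\lambda|^2-C)\|u\|^2$.

In either case, for large $|\lambda|$, the operator $H_\theta$ is invertible at the chosen angle and $\|S_\theta\|\le1$. The chosen angle is $0$ when $\phi=0$ or $\phi\ge3\pi/5$. With (10), this proves the last assertion of the proposition.

*Step 4: return to $\theta=0$.* Let $I\subset[0,\theta_1]$ be the largest interval containing the chosen angle on which $H_\theta$ is invertible. It is relatively open. For $f,g\in\mathcal S$ and $\theta\in I$, (7) gives
$$\langle\dot S_\theta f,g\rangle=\langle VS_\theta f,g\rangle-\langle f,V^*S_\theta^*g\rangle .$$
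By (11),
$$\|\dot S_\theta\|\le C\big(1+|\lambda|^{1+1/m}\|S_\theta\|\big).$$
Gronwall's inequality and (10) bound $\|S_\theta\|_{\mathcal V^*\to\mathcal V}$ by $\exp(C|\lambda|^{1+1/m})$ throughout $I$. A norm limit of operators with uniformly bounded inverses is invertible, so $I$ is closed. Hence $0\in I$. ∎

## 6. Proof of Theorem 2

Give $\mathcal V$ the equivalent norm $\|L^{1/2}u\|$. Then $\mathcal A^{-1}$ is unitarily equivalent to
$$\mathcal C=\begin{pmatrix}2L^{-1/2}PL^{-1/2}&-L^{-1/2}\\L^{-1/2}&0\end{pmatrix}\quad\text{on }L^2\oplus L^2,$$
and
$$1-\lambda\mathcal C=\begin{pmatrix}1&\lambda L^{-1/2}\\0&1\end{pmatrix}\begin{pmatrix}1+K(\lambda)&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\lambda L^{-1/2}&1\end{pmatrix}. \tag{12}$$
By (4), the order of a zero of $\mathcal D$ is the trace of the residue of $(1+K)^{-1}K'$. This number is unchanged by invertible holomorphic factors [GS]. By (12), it equals the algebraic multiplicity of the eigenvalue of $\mathcal A$. The eigenvalues are nonreal and symmetric under complex conjugation.

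The bound after (1) gives $\operatorname{Tr}e^{-tL}\le Ct^{-\rho/2}$ for $t\le1$. So the singular values of $L^{-1/2}$, and hence those of $\mathcal C$, are $O(j^{-1/\rho})$. Weyl's product inequality then yields the known upper bound
$$\#\{j:|\lambda_j|\le r\}=O(r^\rho). \tag{13}$$
Proposition 6 gives (a) as soon as the spectrum is infinite, which will follow from (b).

### The Killing trace

Since $M>2N$ is even, Hadamard's factorization gives
$$\partial_\lambda^M\log\mathcal D=-(M-1)!\sum_j(\lambda-\lambda_j)^{-M}.$$
By Proposition 6, $|\operatorname{Im}\lambda_j|\ge c|\lambda_j|$. With (13), this shows that the series converges in $L^1(\mathbb R)$. Insert it in Proposition 4 and take residues. We obtain
$$T(y):=\sum_{\operatorname{Im}\lambda_j>0}e^{iy\lambda_j}=yW(y),\qquad y>0. \tag{14}$$

Since $P\ge0$, (2) and (3) extend $W$ holomorphically to $0<\arg y<\pi/4$, continuously up to the positive axis. Proposition 6 and (13) do the same for $T$. So (14) holds in this sector. In particular it holds at $y=\tau\eta$, where $\tau>0$ and $\eta=e^{i\theta_0}$, because $\theta_0\le\pi/6$.

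### Proof of (b)

Put $P^\tau(u)=\tau P(\tau^{-1/m}u)$. Then $P^\tau\to p$ locally uniformly as $\tau\to0$, and $P^\tau\ge c|u|^m-C$ for $\tau\le1$. With $\varepsilon=\sqrt{2s}\,\tau^{1+1/m}$, formula (2) becomes
$$\tau^{d/m}J(s\tau^2,\tau\eta)=\mathbb E\int\exp\Big(i\eta\,\overline{P^\tau(u+\varepsilon b)}-s\operatorname{Var}P^\tau(u+\varepsilon b)\Big)du .$$
For fixed $s$ and $b$, dominated convergence shows that the inner integral tends to
$$\int e^{i\eta p}du=(-i\eta)^{-d/m}\int e^{-p}du=\eta^d\int e^{-p}du .$$
Here we used $-i\eta=e^{-im\theta_0}$. By Jensen's inequality, the inner integral has modulus at most $\int e^{-(\sin\theta_0)P^\tau}du\le C$, uniformly in $s$, $b$ and $\tau\le1$.

We may therefore pass to the limit in the integral defining $W$. Use (5) with $n=d+1$, together with $c_{d+1}=(2\pi)^{-d}\int e^{-|\xi|}d\xi$. The powers of $\eta$ cancel, and
$$\tau^\rho\,T(\tau\eta)\longrightarrow(2\pi)^{-d}\iint e^{-|\xi|-p(x)}dx\,d\xi=\frac{\Gamma(\rho+1)}{(2\pi)^{d}}\operatorname{Vol}\{|\xi|+p\le1\}. \tag{15}$$
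In particular the spectrum is infinite, which proves (a).

For the eigenvalues in the upper half-plane write $\mu_j=e^{-i\phi_0}\lambda_j$. Then $T(\tau\eta)=\sum e^{-\tau\mu_j}$ and $\arg\mu_j\to0$. For large $j$,
$$|e^{-\tau\mu_j}-e^{-\tau|\mu_j|}|\le|\arg\mu_j|\,\tau|\mu_j|\,e^{-\tau|\mu_j|/2}.$$
By (13) the sum of these differences is $o(\tau^{-\rho})$. So (15) also holds with $\sum e^{-\tau|\mu_j|}$ in place of $T(\tau\eta)$. Karamata's Tauberian theorem gives
$$\#\{j:|\mu_j|\le r\}\sim(2\pi)^{-d}\operatorname{Vol}\{|\xi|+p\le1\}\,r^\rho .$$
The lower half-plane contributes the same number. This proves (b).

### Proof of (c)

We use the Phragmén–Lindelöf method of Keldysh. Let $g$ be orthogonal to the root vectors of $\mathcal C$ for all nonzero eigenvalues. For any $f$, the function
$$h(\lambda)=\langle(1-\lambda\mathcal C)^{-1}f,g\rangle$$
is entire, because the principal parts of the resolvent take values in the root spaces. Carleman's inequality [DS, §XI.9] states that
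$$\|{\det}_N(1-\lambda\mathcal C)\,(1-\lambda\mathcal C)^{-1}\|\le\exp(C\langle\lambda\rangle^N).$$
Thus $h$ is an entire quotient of entire functions of finite order, so it has finite order.

Choose $\delta$ small in terms of this order. By (12) and Proposition 6, $|h(\lambda)|\le Ce^{C|\lambda|^{3/2}}$ outside the sectors $|\arg\lambda\mp\phi_0|<\delta$. Inside them, apply Phragmén–Lindelöf to $h(\lambda)\exp(-C'(e^{\mp i\phi_0}\lambda)^{3/2})$ with $C'$ large. It follows that $h$ has order at most $3/2$, whatever the dimension.

Again by (12) and Proposition 6, $h=O(\langle\lambda\rangle^6)$ on the positive axis and where $|\arg\lambda|\ge3\pi/5$. The two remaining sectors have opening $3\pi/5<2\pi/3$, so Phragmén–Lindelöf extends this bound to them. Hence $h$ is a polynomial of degree at most $6$.

Its Taylor coefficient $\langle\mathcal C^7f,g\rangle$ therefore vanishes for every $f$. The matrix form of $\mathcal C$ shows that $\mathcal C^*$ is injective, so $g=0$. Thus the root vectors of $\mathcal A$ are complete. Their first components are the generalized eigenfunctions of the pencil, which proves the last assertion. ∎
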